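\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\bo}{\mathbf}
\newcommand{\ca}{\mathcal}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[The Hasse principle for split forms]{The Hasse principle for split forms in quasi-polynomially many variables}
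\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11D72, 11P55, 14G12, 94A17}

\begin{document}

\begin{abstract}
We prove the Hasse principle and weak approximation for every smooth hypersurface $F(\bo x)=G(\bo y)$ of degree $d$ over $\Q$ in which each side has at least $d^{3\log_2d+8}$ variables. Earlier methods need a number of variables exponential in $d$. The two forms may share any number of further variables, and we obtain a lower bound of the expected order for the number of rational points. The proof replaces Weyl differencing by an entropy inequality.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth hypersurface over $\Q$ of degree $d$ in $n>\max\{d,4\}$ variables is expected to satisfy the Hasse principle and weak approximation. Birch \cite{Birch} proved this when $n$ is exponentially large in $d$, and the best condition now available for the Hasse principle is $n\geq 2^{d+1}-3$, due to Diao and Wurzinger \cite{DW2}. Far fewer variables suffice for diagonal forms, whose exponential sums have many independent factors. To our knowledge, it has been open whether a subexponential number suffices for the equation $F(\bo x)=G(\bo y)$ with arbitrary non-singular $F$ and $G$. We show that it does.

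\subsection*{Main result}
For $d\geq3$ put
\begin{equation}\label{eq:n0}
k=\lceil 3\log_2(4d)\rceil,\qquad n_0(d)=d\binom{d+k-1}{k}\leq d^{k+1}\leq d^{3\log_2d+8}.
\end{equation}
Let $\bo x,\bo y,\bo z$ be disjoint sets of $n_1,n_2,n_3$ variables, where $n_3=0$ is allowed, and let $n=n_1+n_2+n_3$. We study integer forms of degree $d$ of the shape
\begin{equation}\label{eq:split}
H(\bo x,\bo y,\bo z)=F(\bo x,\bo z)+G(\bo y,\bo z),
\end{equation}
that is, forms in which no monomial involves both $\bo x$ and $\bo y$. Let $V\subset\mathbb P^{n-1}$ be the locus where $H=0$ and $\nabla H\neq\bo0$.

\begin{theorem}\label{thm:main}
Suppose that $F(\bo x,\bo0)$ and $G(\bo y,\bo0)$ are non-singular and that $n_1,n_2\geq n_0(d)$. If $V(\Q_v)\neq\emptyset$ for every place $v$, then $V(\Q)$ is dense in $\prod_vV(\Q_v)$. Moreover, for all large $B$, the number of points of $V(\Q)$ of naive height at most $B$ is then $\gg_H B^{n-d}$.
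\end{theorem}

For direct sums this gives a statement of the same shape as Birch's theorem. By the \emph{rank} of a form we mean the codimension of the affine variety on which its gradient vanishes.

\begin{corollary}\label{cor:sum}
Theorem~\ref{thm:main} holds for $H=F(\bo x)+G(\bo y)$ whenever $F$ and $G$ are forms of degree $d$ and rank at least $n_0(d)$, whether singular or not.
\end{corollary}

\begin{remark}[Number of variables]
We have $\log n_0(d)=O((\log d)^2)$. For example, $n_0(256)<2^{149}$, whereas \cite{DW2} needs $2^{257}-3$ variables in this degree. For small $d$ the earlier results are stronger.
\end{remark}

\begin{remark}[Size of the family]
If $n_1=n_2=n_0(d)$, then \eqref{eq:split} excludes a proportion at most $(dn_0(d)/n)^2$ of the monomials of degree $d$. So for $n=d^2n_0(d)$ all but a proportion $d^{-2}$ of the coefficients of $H$ are free, subject only to the two open conditions in Theorem~\ref{thm:main}.
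\end{remark}

\begin{remark}[Limitations]
We do not treat arbitrary smooth hypersurfaces, and we do not obtain an asymptotic formula. The method controls the typical values of a form but says nothing about a prescribed value. The splitting is used to write $0$ as a sum of two typical values.
\end{remark}

\subsection{Integers represented by forms}
Theorem~\ref{thm:main} comes from a bound for the mean of an arbitrary bounded function over the values of one polynomial, stated as Theorem~\ref{thm:mean}. Here are two further consequences.

\begin{theorem}[Positive density]\label{thm:density}
A non-singular integer form of degree $d$ in at least $n_0(d)$ variables represents $\gg N$ integers in $[-N,N]$ for all large $N$.
\end{theorem}

\begin{theorem}[Waring's problem with two summands]\label{thm:waring}
Let $H$ be a non-singular form \eqref{eq:split} with $F(\bo x,\bo0)$ and $G(\bo y,\bo0)$ non-singular and $n_1,n_2\geq n_0(d)$. Let $N$ be an integer with $|N|$ sufficiently large in terms of $H$. Suppose that $H=N$ has a solution in $\R^n$, and one in $\Z_p^n\setminus p\Z_p^n$ for every prime $p$. Then it has $\gg_H|N|^{n/d-1}$ integer solutions of size $O_H(|N|^{1/d})$.
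\end{theorem}

In particular, if $F$ is non-singular in at least $n_0(d)$ variables, then every large integer satisfying these local conditions is of the form $F(\bo x)+F(\bo y)$.

\subsection{Entropy in place of differencing}
Let $X$ be a random integer point in a box of side about $P$. The entropy of $F(X)$ is at most $d\log P+O(1)$, and we show that it is nearly this large. Restrict a polynomial of degree $j$ to the line through $X$ in a fixed direction. Its non-constant Taylor coefficients have degrees $1,\dots,j$ in $X$, and they are determined by $j$ values on the line. Each of these values has nearly the distribution of the value at $X$. The loss of entropy of the polynomial is therefore at most the average loss of its Taylor coefficients.

One direction thus halves the degree on average, while one Weyl difference lowers it by one. After $O(\log d)$ directions nearly all the weight lies on linear polynomials, and there are only $d^{O(\log d)}$ of them. We choose the directions so that these have full entropy. This is done in \S\ref{s:entropy}. In \S\ref{s:mean} we use the entropy bound to control the minor arcs. In \S\ref{s:proof} we deduce that $F$ and $-G$ each represent three quarters of one and the same arithmetic progression, so that they have many values in common.

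The entropy inequality is in the spirit of Shearer's lemma \cite{CGFS} and of the entropy form of the arithmetic Kakeya problem \cite{GR}. The gain of a factor $2$ for each direction resembles Bourgain's treatment of $(n,k)$-Besicovitch sets \cite{Bourgain}. On the minor arcs we average over two coefficients of a polynomial in one variable, as in the work of Browning, Sofos and Ter\"av\"ainen \cite{BST}. With exponentially many variables, estimates for the mean of an arbitrary function over polynomial values are given by Destagnol, Lyczak and Sofos \cite{DLS}.

\subsection{Previous results}
Birch \cite{Birch} proved the smooth Hasse principle for forms of rank greater than $(d-1)2^d$. Browning and Prendiville \cite{BP} and Diao and Wurzinger \cite{DW1} improved the lower order terms, and \cite{DW2} reached rank $2^{d+1}-3$. For diagonal forms a polynomial number of variables is classical \cite{DL}, and Chow and Dietmann \cite{CD} have obtained a linear bound in Waring's problem. Mean value methods also apply to sums of forms in a few variables each \cite{Wooley,PPW}, but the number of summands has to grow with $d$. Splittings into two or three parts have been exploited for cubic forms by Browning \cite{Browning} and by Xue and Dai \cite{XD}.

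Browning, Le Boudec and Sawin \cite{BLS} proved the Hasse principle for almost all Fano hypersurfaces of dimension at least three, ordered by height. Over $\mathbb F_q(t)$, with $q$ large and characteristic greater than $d$, Hase-Liu \cite{HL} showed by geometric means that quadratically many variables suffice.

\begin{notation}
Throughout, $d\geq3$ and $k$ is as in \eqref{eq:n0}. A form is non-singular if its gradient has no non-zero complex zero. We write $|\cdot|$ for the maximum norm, $\|\alpha\|$ for the distance from $\alpha$ to $\Z$, $\e(\alpha)=\exp(2\pi i\alpha)$ and $\partial_{\bo u}=\bo u\cdot\nabla$. The valuation $v_p$ of a vector is the least valuation of its entries. Shannon entropy is denoted by $\Ent$, and we use its standard properties \cite[Chapter 2]{CT} freely.
\end{notation}

\section{The entropy tool}\label{s:entropy}

The result of this section, Theorem~\ref{thm:entropy}, is stated in \S\ref{ss:statement}. We choose the directions in \S\ref{ss:directions} and complete the proof in \S\ref{ss:halving}.

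\subsection{Taylor coefficients at a random point}\label{ss:statement}
The following setting is in force in \S\ref{s:entropy} and \S\ref{s:mean}.

\begin{definition}\label{def:setting}
Fix a non-singular form $\Phi\in\Z[x_1,\dots,x_s]$ of degree $d$ with $s\geq n_0(d)$. Fix also $C\geq1$, a positive integer $W$, a vector $\bo c\in\Z^s$ and a product $\ca B\subset\R^s$ of compact intervals of positive length. For large real $P$, let $\ca F(P)$ be the set of $f\in\Z[\bo x]$ such that $\deg(f-\Phi)<d$ and every monomial of degree $j<d$ has coefficient at most $CP^{d-j}$ in absolute value. Let $X$ be uniformly distributed on
\[
\ca S=P\ca B\cap(\bo c+W\Z^s),
\]
and put $T=\lfloor P/\log P\rfloor$.
\end{definition}

All estimates are for $P\to\infty$. They may depend on the fixed data but are uniform in $f\in\ca F(P)$. Since $k\geq11$, we have $s\geq 3\binom{13}{2}>200$.

\begin{theorem}\label{thm:entropy}
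There is $\bo v\in W\Z^s$, depending only on $\Phi$ and $W$, with the following property. Let $P$ be large, let $f\in\ca F(P)$ and write $f(\bo x+t\bo v)=\sum_{i=0}^df_i(\bo x)t^i$. Then
\[
\Ent\bigl(f_0(X),\dots,f_{d-1}(X)\bigr)\geq\Bigl(\frac{d(d+1)}2-\frac1{192}\Bigr)\log P.
\]
\end{theorem}

As $f_i(X)\ll P^{d-i}$, the left-hand side is at most $\frac12d(d+1)\log P+O(1)$.

\subsection{Choosing the directions}\label{ss:directions}

\begin{lemma}\label{lem:generic}
Let $L$ be a $\Q$-vector space of forms of degree $d-1$ in $m$ variables, with $\dim L\leq s$. There are $\bo u_1,\dots,\bo u_m\in W\Z^s$ such that the map $\lambda\mapsto\lambda(\partial_{\bo u_1},\dots,\partial_{\bo u_m})\Phi$, from $L$ to linear forms in $\bo x$, is injective.
\end{lemma}

\begin{proof}
For non-zero $\lambda\in L\otimes\CC$ let $Y_\lambda\subset\CC^{ms}$ be the set of $(\bo u_1,\dots,\bo u_m)$ with $\lambda(\partial_{\bo u_1},\dots,\partial_{\bo u_m})\Phi=0$. We claim that $\dim Y_\lambda\leq(m-1)s$. An invertible linear change of the variables of $\lambda$ amounts to an invertible linear change of the $\bo u_i$. We may thus assume that the $(d-1)$-th power of the first variable has coefficient $1$ in $\lambda$. The equations of $Y_\lambda$ are then
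\[
(d-1)!\,\frac{\partial\Phi}{\partial x_j}(\bo u_1)+(\text{terms of degree less than $d-1$ in $\bo u_1$})=0\qquad(1\leq j\leq s).
\]
For fixed $\bo u_2,\dots,\bo u_m$ they have no solution $\bo u_1$ at infinity, because $\Phi$ is non-singular. So they have finitely many solutions, and the claim follows.

The variety of pairs $([\lambda],(\bo u_i))\in\mathbb P(L\otimes\CC)\times\CC^{ms}$ with $(\bo u_i)\in Y_\lambda$ therefore has dimension at most $s-1+(m-1)s<ms$. Its projection to $\CC^{ms}$ cannot contain the Zariski dense set $(W\Z^s)^m$.
\end{proof}

For $\bo a=(a_0,\dots,a_k)\in\Z_{\geq0}^{k+1}$ put $\deg\bo a=d-(a_0+\dots+a_k)$. When $\deg\bo a=1$, define forms $\lambda_{\bo a,b}$ of degree $d-1$ in the variables $U_0,U_1,U_1',\dots,U_k,U_k'$ by
\[
U_0^{a_0}\prod_{i=1}^k(U_i+tU_i')^{a_i}=\sum_{b=0}^{d-1-a_0}t^b\lambda_{\bo a,b}.
\]
These forms are non-zero and no two of them share a monomial, so they are linearly independent. There are at most $d\binom{d+k-1}{k}\leq s$ of them. Lemma~\ref{lem:generic} supplies vectors $\bo v,\bo u_1,\bo u_1',\dots,\bo u_k,\bo u_k'\in W\Z^s$ for which the integer linear forms
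\[
\ell_{\bo a,b}=\lambda_{\bo a,b}(\partial_{\bo v},\partial_{\bo u_1},\partial_{\bo u_1'},\dots,\partial_{\bo u_k},\partial_{\bo u_k'})\Phi
\]
are linearly independent. We fix these vectors and put $\bo w_i=\bo u_i+T\bo u_i'$.

Let $f_{\bo a}\in\Z[\bo x]$ be the coefficient of $t_0^{a_0}\cdots t_k^{a_k}$ in $f(\bo x+t_0\bo v+t_1\bo w_1+\dots+t_k\bo w_k)$. It has degree at most $\deg\bo a$, and $f_{\bo a}(X)\ll P^{d-a_0}$. Let $\ca I$ be the set of $\bo a$ with $\deg\bo a\geq1$. For $\ca A\subset\ca I$ write $f_{\ca A}=(f_{\bo a})_{\bo a\in\ca A}$, and define the \emph{weight} and the \emph{deficiency} of $\ca A$ by
\[
w(\ca A)=\sum_{\bo a\in\ca A}(d-a_0),\qquad \Delta(\ca A)=w(\ca A)-\frac{\Ent(f_{\ca A}(X))}{\log P}.
\]

\begin{lemma}\label{lem:linear}
If every element of $\ca A$ has degree $1$, then $\Delta(\ca A)\leq o(1)$.
\end{lemma}

\begin{proof}
There are $w(\ca A)$ forms $\ell_{\bo a,b}$ with $\bo a\in\ca A$. They are fixed and linearly independent, so the vector $(\ell_{\bo a,b}(X))$ takes each value with probability $O(P^{-w(\ca A)})$. Now
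\[
a_0!\cdots a_k!\,f_{\bo a}(\bo x)=\sum_{b=0}^{d-1-a_0}T^b\ell_{\bo a,b}(\bo x)+\text{constant}.
\]
Hence $f_{\bo a}(X)$ determines $\ell_{\bo a,0}(X)$ modulo $T$. Since $\ell_{\bo a,0}(X)\ll P$, this leaves $O(\log P)$ possibilities. Each of them determines $\ell_{\bo a,1}(X)$ modulo $T$, and so on. Thus $f_{\ca A}(X)$ takes each value with probability $O((P^{-1}\log P)^{w(\ca A)})$, and its entropy is at least $w(\ca A)\log P-O(\log\log P)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:entropy}}\label{ss:halving}
We first check that translations of size $O(T)$ hardly affect entropy.

\begin{lemma}\label{lem:shift}
Let $\bo h\in W\Z^s$ with $|\bo h|\ll T$. Then $\Pr(X+\bo h\notin\ca S)\ll1/\log P$, and
\[
\Ent(\phi(X+\bo h))=\Ent(\phi(X))+O(1)
\]
uniformly for all functions $\phi$ on $\Z^s$.
\end{lemma}

\begin{proof}
If $X+\bo h\notin\ca S$, then $X$ lies within $O(T)$ of the boundary of $P\ca B$. This gives the first claim. Choose a bijection $\ca S\to\ca S+\bo h$ that fixes the intersection pointwise, and let $X'$ be the image of $X$. Then $X'$ is distributed as $X+\bo h$, and $\Pr(X'\neq X)\ll1/\log P$. By Fano's inequality, both $\Ent(\phi(X')\mid\phi(X))$ and $\Ent(\phi(X)\mid\phi(X'))$ are at most $\log2+\Pr(X'\neq X)\log\#\ca S=O(1)$.
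\end{proof}

For $0\leq i\leq k$ let $\ca I_i$ be the set of $\bo a\in\ca I$ with $a_{i+1}=\dots=a_k=0$, so that $\ca I_k=\ca I$. Let $\bo e_i$ be the unit vector for the coordinate $a_i$. Given $1\leq i\leq k$ and $\ca A\subset\ca I_{i-1}$, put
\[
\ca A^+=\{\bo a+b\bo e_i:\bo a\in\ca A,\ 0\leq b<\deg\bo a\}\subset\ca I_i,\qquad \ca A_j=\{\bo a\in\ca A:\deg\bo a\leq j\}.
\]
We write $\ca A_j^+$ for $(\ca A_j)^+$. The sets $\{\bo a\}^+$ are disjoint for distinct $\bo a\in\ca I_{i-1}$.

\begin{lemma}\label{lem:step}
Put $c_j=1/j-1/(j+1)$ for $1\leq j<d$, and $c_d=1/d$. For $1\leq i\leq k$ and $\ca A\subset\ca I_{i-1}$ we have
\[
\Delta(\ca A)\leq\sum_{j=1}^dc_j\Delta(\ca A_j^+)+o(1).
\]
\end{lemma}

\begin{proof}
For $\bo a\in\ca A$ we have $a_i=0$, and so
\[
f_{\bo a}(\bo x+t\bo w_i)=\sum_{b=0}^{\deg\bo a}t^bf_{\bo a+b\bo e_i}(\bo x).
\]
The last coefficient does not depend on $\bo x$. Fix $1\leq j\leq d$ and let $\ca U=\ca A_j\setminus\ca A_{j-1}$. By the displayed identity, $f_{\ca A_{j-1}^+}(X)$ determines $f_{\ca A_{j-1}}(X+t\bo w_i)$ for every $t$. By interpolation, the $j$ vectors $f_{\ca U}(X+t\bo w_i)$ with $0\leq t<j$ determine $f_{\ca U^+}(X)$. Subadditivity and Lemma~\ref{lem:shift} now give
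\begin{align*}
\Ent\bigl(f_{\ca U^+}(X)\mid f_{\ca A_{j-1}^+}(X)\bigr)
&\leq\sum_{t=0}^{j-1}\Ent\bigl(f_{\ca U}(X+t\bo w_i)\mid f_{\ca A_{j-1}}(X+t\bo w_i)\bigr)\\
&=j\Ent\bigl(f_{\ca U}(X)\mid f_{\ca A_{j-1}}(X)\bigr)+O(1).
\end{align*}
Since $w(\ca U^+)=jw(\ca U)$, the chain rule turns this into
\[
\Delta(\ca A_j)-\Delta(\ca A_{j-1})\leq\frac1j\bigl(\Delta(\ca A_j^+)-\Delta(\ca A_{j-1}^+)\bigr)+o(1).
\]
Sum over $j$, using $\ca A_0=\emptyset$ and $\ca A_d=\ca A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Put $\Lambda(\ca A)=\sum_{\bo a\in\ca A}(d-a_0)(\deg\bo a-1)$. We show by downward induction on $i$ that
\begin{equation}\label{eq:induction}
\Delta(\ca A)\leq2^{i-k}\Lambda(\ca A)+o(1)\qquad(\ca A\subset\ca I_i).
\end{equation}
For $i=k$, let $\ca A_1$ consist of the elements of $\ca A$ of degree $1$. Then Lemma~\ref{lem:linear} gives
\[
\Delta(\ca A)\leq\Delta(\ca A_1)+w(\ca A\setminus\ca A_1)\leq\Lambda(\ca A)+o(1).
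\]
Now assume \eqref{eq:induction} for some $i\geq1$, and let $\ca A\subset\ca I_{i-1}$. If $\bo a\in\ca A$ has degree $l$, then $\Lambda(\{\bo a\}^+)=(d-a_0)l(l-1)/2$, while $\sum_{j\geq l}c_j=1/l$. Hence
\[
\sum_{j=1}^dc_j\Lambda(\ca A_j^+)=\frac12\Lambda(\ca A),
\]
and Lemma~\ref{lem:step} gives \eqref{eq:induction} for $i-1$.

Finally, $f_{\ca I_0}=(f_0,\dots,f_{d-1})$, $w(\ca I_0)=d(d+1)/2$ and $\Lambda(\ca I_0)=\sum_{l\leq d}l(l-1)<d^3/3$. Since $2^k\geq64d^3$, we get $\Delta(\ca I_0)\leq1/192$ for large $P$.
\end{proof}

\section{Means over polynomial values}\label{s:mean}

In \S\ref{ss:mean} we state a bound for the mean of $\psi(f(X))$ in terms of the $\ell^2$-norm of $\psi$. The minor arcs are treated in \S\ref{ss:minor} by means of Theorem~\ref{thm:entropy}, and the major arcs in \S\ref{ss:major}. The two estimates are combined in \S\ref{ss:combine}.

\subsection{The bound}\label{ss:mean}
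Choose an integer $p_0(\Phi)\geq\max\{100,d^4\}$ such that $\nabla\Phi$ has no non-zero zero over $\overline{\mathbb F}_p$ for any prime $p>p_0(\Phi)$. In this section we assume that $W$ is divisible by every prime $p\leq p_0(\Phi)$.

\begin{theorem}\label{thm:mean}
Fix a positive integer $M$ and a real number $J>0$, and let $P$ be sufficiently large. Suppose that $f\in\ca F(P)$ has the following two properties.
\begin{enumerate}
\item We have $f(\bo c+W\bo y)=f(\bo c)+Mg(\bo y)$, where $g\in\Z[\bo y]$ reduces to a non-zero linear form modulo each prime dividing $W$.
\item If $\boldsymbol\xi$ is uniformly distributed on $\ca B$, then $P^{-d}f(P\boldsymbol\xi)$ has a probability density bounded by $J$.
\end{enumerate}
Then, for every finitely supported $\psi:\Z\to\CC$ with $|\psi|\leq1$,
\[
|\E\,\psi(f(X))|\leq\frac1{20}+\Bigl(\frac{1.02\,MJ}{P^d}\sum_{m\in\Z}|\psi(m)|^2\Bigr)^{1/2}.
\]
\end{theorem}

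Put $Q=P^{1/7}$, and let $\ca R$ be the set of $r\in\Q/\Z$ of denominator at most $Q$. Let $\mathfrak M$ be the union of the disjoint arcs $\|\alpha-r\|\leq QP^{-d}$ with $r\in\ca R$, and let $\mathfrak m$ be its complement in $\R/\Z$. With $\widehat\psi(\alpha)=\sum_m\psi(m)\e(-\alpha m)$ we have $\psi=\psi_1+\psi_2$, where
\[
\psi_1(m)=\int_{\mathfrak M}\widehat\psi(\alpha)\e(\alpha m)\,\mathrm d\alpha,\qquad
\psi_2(m)=\int_{\mathfrak m}\widehat\psi(\alpha)\e(\alpha m)\,\mathrm d\alpha.
\]
Let $\bo v$ be the vector in Theorem~\ref{thm:entropy}. For a function $\phi$ on $\Z$ define
\[
A\phi(\bo x)=\frac1T\sum_{t=1}^T\phi(f(\bo x+t\bo v)).
\]
All estimates below are uniform in $\psi$.

\subsection{The minor arcs}\label{ss:minor}

\begin{lemma}\label{lem:minor}
There is a set $\ca G\subset\ca S$ with $\Pr(X\notin\ca G)\leq1/24+o(1)$ such that
\[
\E\,\bo1_{\ca G}(X)|A\psi_2(X)|^2\ll P^{-d-1/56}(\log P)^2\|\psi\|_2^2.
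\]
\end{lemma}

\begin{proof}
Write $Y=(f_0,f_1)$ and $Z=(f_2,\dots,f_{d-1})$. As $f_i(X)\ll P^{d-i}$, Theorem~\ref{thm:entropy} gives
\[
\Ent(Y(X)\mid Z(X))\geq(2d-1-1/192)\log P-O(1).
\]
Choose a constant $C_1\geq1$ such that $Y(X)$ takes at most $C_1P^{2d-1}$ values. For $\bo x\in\ca S$ put
\[
\pi(\bo x)=\Pr\bigl(Y(X)=Y(\bo x)\mid Z(X)=Z(\bo x)\bigr),\qquad \eta(\bo x)=\log\bigl(C_1P^{2d-1}\pi(\bo x)\bigr).
\]
Then $\E\,\eta(X)\leq(\log P)/192+O(1)$. Also $\E\exp(-\eta(X))\leq1$, so the negative part of $\eta(X)$ has mean at most $1$. Let $\ca G$ be the set where $\eta\leq(\log P)/8$. Markov's inequality gives $\Pr(X\notin\ca G)\leq8/192+o(1)$, and on $\ca G$ we have $\pi\leq P^{9/8-2d}$.

Condition on the value of $Z(X)$. Then $f(X+t\bo v)=f_0(X)+f_1(X)t+\chi(t)$ for a fixed polynomial $\chi\in\Z[t]$, and $|f_1(X)|\leq L$ for some $L\asymp P^{d-1}$. By Parseval's identity, the conditional mean of $\bo1_{\ca G}|A\psi_2|^2$ is at most
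\begin{align*}
&P^{9/8-2d}\sum_{|l|\leq L}\sum_{m\in\Z}\Bigl|\frac1T\sum_{t=1}^T\psi_2(m+lt+\chi(t))\Bigr|^2\\
&\qquad=P^{9/8-2d}\int_{\mathfrak m}|\widehat\psi(\alpha)|^2\sum_{|l|\leq L}\Bigl|\frac1T\sum_{t=1}^T\e\bigl(\alpha(lt+\chi(t))\bigr)\Bigr|^2\mathrm d\alpha.
\end{align*}
Let $\alpha\in\mathfrak m$. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\leq P^d/Q$ and $\|\alpha-a/q\|\leq Q/(qP^d)\leq q^{-2}$, and necessarily $q>Q$. Expand the square and sum over $l$ first. By the usual estimate from the proof of Weyl's inequality \cite[Lemma 3.1]{Davenport}, the sum over $l$ in the integrand is
\[
\ll\frac1T\sum_{|h|<T}\min\{L,\|h\alpha\|^{-1}\}\ll\Bigl(\frac1q+\frac1T\Bigr)(L+q\log q)\ll\frac{P^{d-1}(\log P)^2}{Q}.
\]
Since $1/8-1/7=-1/56$, the lemma follows on averaging over $Z(X)$.
\end{proof}

\subsection{The major arcs}\label{ss:major}
To be uniform in the lower order terms of $f$, we sieve out its critical points modulo primes. Let $\ca P$ be the set of primes $p\leq Q$ not dividing $W$. Put $\omega(\bo x)=1$ if no $p\in\ca P$ divides $\nabla f(\bo x)$, and $\omega(\bo x)=0$ otherwise.

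For $p\in\ca P$ the system $\nabla f=\bo0$ has no solution at infinity over $\overline{\mathbb F}_p$. B\'ezout's theorem therefore gives
\begin{equation}\label{eq:bezout}
\#\{\bo x\in\mathbb F_p^s:\nabla f(\bo x)=\bo0\}\leq(d-1)^s\leq p^{s/4}.
\end{equation}
As $p\nmid d$ and the leading form of $f$ is non-singular modulo $p$, Deligne's theorem \cite[Th\'eor\`eme 8.4]{Deligne} gives
\begin{equation}\label{eq:deligne}
\Bigl|\sum_{\bo x\in\mathbb F_p^s}\e(af(\bo x)/p)\Bigr|\leq(d-1)^sp^{s/2}\leq p^{3s/4}\qquad(p\nmid a).
\end{equation}
Write $\langle\theta\rangle$ for the mean of a periodic function $\theta$ on $\bo c+W\Z^s$, and put $S(r)=\langle\omega\,\e(rf)\rangle$.

\begin{lemma}\label{lem:series}
Under the hypotheses of Theorem~\ref{thm:mean}, the sum of $|S(r)|$ over all $r\in\Q/\Z$ whose denominator has no prime factor exceeding $Q$ is at most $1.01M$.
\end{lemma}

\begin{proof}
Write $r=\sum_{p\leq Q}r_p$, where the denominator of $r_p$ is a power of $p$. By the Chinese remainder theorem $S(r)=\prod_{p\leq Q}S_p(r_p)$. Here $S_p(r_p)$ is the mean of $\e(r_pf)$ if $p\mid W$, and the mean of $\bo1_{p\nmid\nabla f}\,\e(r_pf)$ if $p\in\ca P$.

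Let $p\mid W$. By (1) and Hensel's lemma, $g$ is uniformly distributed modulo every power of $p$. So $|S_p(r_p)|$ is $1$ if $Mr_p=0$ in $\Q/\Z$, and is $0$ otherwise. These values sum to $p^{v_p(M)}$.

Let $p\in\ca P$ and $p\nmid a$. We have $|S_p(0)|\leq1$, and $|S_p(a/p)|\leq2p^{-s/4}\leq p^{-3}$ by \eqref{eq:bezout} and \eqref{eq:deligne}. For $j\geq2$, replacing $\bo x$ by $\bo x+p^{j-1}\bo y$ and averaging over $\bo y$ shows that $S_p(a/p^j)=0$. So the values $|S_p(r_p)|$ sum to at most $1+p^{-2}$. It remains to note that
\[
\prod_{p>100}(1+p^{-2})\leq\prod_{m>100}(1-m^{-2})^{-1}=1.01.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:major}
Under the hypotheses of Theorem~\ref{thm:mean},
\[
\E\,\omega(X)|\psi_1(f(X))|^2\leq(1.01MJ+o(1))P^{-d}\|\psi\|_2^2.
\]
\end{lemma}

\begin{proof}
For $r\in\ca R$ and $u\in\R$ put
\[
\phi_r(u)=\int_{|\beta|\leq QP^{-d}}\widehat\psi(r+\beta)\e(\beta u)\,\mathrm d\beta,\qquad b_r=\Bigl(\int_\R|\phi_r(u)|^2\mathrm du\Bigr)^{1/2}.
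\]
Then $\psi_1(m)=\sum_{r\in\ca R}\e(rm)\phi_r(m)$. Plancherel's theorem and Cauchy's inequality give
\[
\sum_{r\in\ca R}b_r^2\leq\|\psi\|_2^2,\qquad \phi_r\ll b_r(QP^{-d})^{1/2},\qquad \phi_r'\ll b_r(QP^{-d})^{3/2}.
\]
Fix $r,r'\in\ca R$. Put $\Gamma(\bo x)=\phi_r(f(\bo x))\overline{\phi_{r'}(f(\bo x))}$ and $K=b_rb_{r'}QP^{-d}$. On $P\ca B$ we have $\Gamma\ll K$ and $|\nabla\Gamma|\ll KQ/P$. Let $\Gamma_0$ be the mean of $\Gamma$ over the real box $P\ca B$. By (2) and Cauchy's inequality,
\begin{equation}\label{eq:real}
|\Gamma_0|\leq J\int_\R|\phi_r(P^du)\phi_{r'}(P^du)|\,\mathrm du\leq JP^{-d}b_rb_{r'}.
\end{equation}
Suppose that $|\theta|\leq1$ and that $\theta$ has period $Wq$ in each coordinate, where $q\leq P$. Cutting $P\ca B$ into cubes of side $Wq$ and a boundary layer, we find that
\begin{equation}\label{eq:riemann}
\E\,\theta(X)\Gamma(X)=\langle\theta\rangle\Gamma_0+O(KqQ/P).
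\end{equation}

The period of $\omega$ is too long for \eqref{eq:riemann}, so we truncate it. Put $D=P^{1/20}$ and
\[
\omega'(\bo x)=\sum_{l\leq D}\mu(l)\bo1_{l\mid\nabla f(\bo x)},
\]
where $l$ runs over products of distinct primes of $\ca P$. We have $|\omega-\omega'|\leq D+1$. If $\omega(\bo x)\neq\omega'(\bo x)$, then $\nabla f(\bo x)$ is divisible by such a product exceeding $D$, and hence by one in $(D,DQ]$. By \eqref{eq:bezout}, both $\E|\omega(X)-\omega'(X)|$ and $\langle|\omega-\omega'|\rangle$ are therefore
\[
\ll D\sum_{l>D}l^{-3s/4}\ll P^{-1}.
\]
The denominator of $r-r'$ is at most $Q^2$. Applying \eqref{eq:riemann} to each term of $\omega'\e((r-r')f)$, with $q\leq Q^2D$, we obtain
\[
\E\,\omega(X)\e((r-r')f(X))\Gamma(X)=S(r-r')\Gamma_0+O(KQ^3D^2/P).
\]

Now sum over $r,r'\in\ca R$. By \eqref{eq:real}, Lemma~\ref{lem:series} and the inequality $2b_rb_{r'}\leq b_r^2+b_{r'}^2$, the main terms contribute at most $1.01MJP^{-d}\|\psi\|_2^2$. Since $(\sum_rb_r)^2\leq Q^2\|\psi\|_2^2$, the errors contribute $O(Q^6D^2P^{-1-d}\|\psi\|_2^2)$. This suffices, as $Q^6D^2/P=P^{-3/70}$.
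\end{proof}

\subsection{Proof of Theorem~\ref{thm:mean}}\label{ss:combine}
Let $\ca G'$ be the set of $\bo x\in\ca G$ such that $\bo x+t\bo v\in\ca S$ and $\omega(\bo x+t\bo v)=1$ for all $1\leq t\leq T$. By convexity and Lemma~\ref{lem:shift}, the first condition fails with probability $o(1)$. By \eqref{eq:bezout}, the second excludes at most $p^{1+s/4}$ residue classes modulo each $p\in\ca P$, and for large $P$ each class has probability at most $2p^{-s}$. Hence
\[
\Pr(X\notin\ca G')\leq\frac1{24}+\sum_{p>100}2p^{1-3s/4}+o(1)\leq0.045
\]
for large $P$.

For $1\leq t\leq T$, translation by $t\bo v$ maps $\ca G'$ injectively into $\{\bo x\in\ca S:\omega(\bo x)=1\}$. Thus
\[
\E\,\bo1_{\ca G'}(X)|A\psi_1(X)|\leq\E\,\omega(X)|\psi_1(f(X))|.
\]
Since $|\psi|\leq1$, Lemma~\ref{lem:shift} gives $\E\,\psi(f(X))=\E\,A\psi(X)+o(1)$. We use $|A\psi|\leq1$ outside $\ca G'$ and $A\psi=A\psi_1+A\psi_2$ on $\ca G'$. By Cauchy's inequality,
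\[
|\E\,\psi(f(X))|\leq0.045+o(1)+\bigl(\E\,\omega(X)|\psi_1(f(X))|^2\bigr)^{1/2}+\bigl(\E\,\bo1_{\ca G}(X)|A\psi_2(X)|^2\bigr)^{1/2}.
\]
By Lemmas~\ref{lem:minor} and~\ref{lem:major}, the last two terms total at most $(\sqrt{1.01MJ}+o(1))P^{-d/2}\|\psi\|_2$. This proves the theorem.\qed

\section{Proof of the main theorems}\label{s:proof}

In \S\ref{ss:quarters} we apply Theorem~\ref{thm:mean} to the indicator function of the set of popular values of one summand. In \S\ref{ss:match} we match the values of the two summands, and in \S\ref{ss:end} we deduce the results of the introduction.

\subsection{Three quarters of a progression}\label{ss:quarters}

\begin{proposition}\label{prop:quarters}
Let $F(\bo x,\bo z)$ be an integer form of degree $d$ such that $\Phi=F(\bo x,\bo0)$ is non-singular in $n_1\geq n_0(d)$ variables. Let $\Sigma$ be a finite set of primes containing all $p\leq p_0(\Phi)$. Take $\Z_p$-points $(\bo x_p,\bo z_p)$ for $p\in\Sigma$ and a real point $(\bo x_\infty,\bo z_\infty)$, at each of which $\bo x\neq\bo0$ and $\nabla_{\bo x}F\neq\bo0$. Fix any sufficiently large integer $\kappa$ and any sufficiently small $\rho>0$. Put $M=\prod_{p\in\Sigma}p^\kappa$ and
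\[
I_F=\bigl\{m\in\Z:\ m\equiv F(\bo x_p,\bo z_p)\bmod p^\kappa\ (p\in\Sigma),\quad |m-P^dF(\bo x_\infty,\bo z_\infty)|\leq\rho P^d\bigr\}.
\]
Let $P$ be sufficiently large and let $\bo z$ be an integer vector with
\begin{equation}\label{eq:z}
\bo z\equiv\bo z_p\bmod p^\kappa\quad(p\in\Sigma),\qquad|\bo z-P\bo z_\infty|\leq\rho^2P.
\end{equation}
Then at least three quarters of the $m\in I_F$ have $\gg P^{n_1-d}$ representations $m=F(\bo x,\bo z)$ with $\bo x\in\Z^{n_1}$ and
\begin{equation}\label{eq:x}
v_p(\bo x-\bo x_p)\geq\kappa/2\quad(p\in\Sigma),\qquad|\bo x-P\bo x_\infty|\leq\rho^{1/2}P,\qquad\gcd(\bo x)\mid M.
\end{equation}
The implied constant is independent of $P$, $\bo z$ and $m$.
\end{proposition}

\begin{proof}
The polynomial $f=F(\cdot,\bo z)$ lies in $\ca F(P)$ for a suitable fixed $C$. We choose the remaining data of Definition~\ref{def:setting} independently of $P$ and $\bo z$.

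Let $\delta_p=v_p(\nabla_{\bo x}F(\bo x_p,\bo z_p))$, and suppose that $\kappa>2\max\{\delta_p,v_p(\bo x_p)\}$ for $p\in\Sigma$. Put $W=\prod_{p\in\Sigma}p^{\kappa-\delta_p}$, and choose $\bo c$ with $\bo c\equiv\bo x_p\bmod p^\kappa$ for $p\in\Sigma$. Then $v_p(\nabla f(\bo c))=\delta_p$. The linear part of $f(\bo c+W\bo y)-f(\bo c)$ thus has valuation exactly $\kappa$ at $p$, and the other coefficients have valuation at least $2(\kappa-\delta_p)>\kappa$. So hypothesis (1) of Theorem~\ref{thm:mean} holds.

After renumbering, $\gamma=(\partial F/\partial x_1)(\bo x_\infty,\bo z_\infty)$ is non-zero. Let $\ca B$ be the box centred at $\bo x_\infty$ with half-length $0.99\rho/|\gamma|$ in the first coordinate and $\rho^2$ in the others. For $\boldsymbol\xi\in\ca B$ we have
\[
P^{-d}f(P\boldsymbol\xi)=F(\boldsymbol\xi,\bo z/P)=F(\bo x_\infty,\bo z_\infty)+\gamma(\xi_1-x_{\infty,1})+O(\rho^2),
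\]
and the derivative of this function in $\xi_1$ is $\gamma+O(\rho)$. These two implied constants depend only on $F$ and the real point. For small $\rho$ it follows that $f(X)$ always lies in $I_F$. On conditioning on $\xi_2,\dots,\xi_{n_1}$, it also follows that hypothesis (2) holds with $J=1.02/(2\rho)$. Since $\#I_F\sim2\rho P^d/M$, Theorem~\ref{thm:mean} gives
\begin{equation}\label{eq:sets}
\Pr(f(X)\in\ca E)\leq\frac1{20}+\Bigl(1.05\,\frac{\#\ca E}{\#I_F}\Bigr)^{1/2}\qquad(\ca E\subset I_F).
\end{equation}

For small $\rho$, every $\bo x\in\ca S$ satisfies the first two conditions in \eqref{eq:x}. In particular $v_p(\bo x)=v_p(\bo x_p)<\kappa$ for $p\in\Sigma$, and $\bo x\neq\bo0$. For $p\notin\Sigma$ the probability that $p\mid X$ is $O(p^{-n_1})$ uniformly in $p$, and it tends to $p^{-n_1}$ as $P\to\infty$. Summing over these primes, which all exceed $100$, gives $\Pr(\gcd(X)\nmid M)\leq1/100$ for large $P$.

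Let $\ca E$ be the set of $m\in I_F$ with
\[
\Pr\bigl(f(X)=m,\ \gcd(X)\mid M\bigr)\geq\frac1{25\,\#I_F}.
\]
Each such $m$ has $\gg P^{n_1-d}$ representations satisfying \eqref{eq:x}. Moreover $\Pr(f(X)\in\ca E)\geq1-1/100-1/25=19/20$. By \eqref{eq:sets} we conclude that $\#\ca E/\#I_F\geq0.9^2/1.05>3/4$.
\end{proof}

\subsection{Matching the two summands}\label{ss:match}
Let $H$ be as in Theorem~\ref{thm:main}. Call a point $\bo u=(\bo x,\bo y,\bo z)$ \emph{regular} if the four vectors $\bo x$, $\bo y$, $\nabla_{\bo x}H(\bo u)$ and $\nabla_{\bo y}H(\bo u)$ are non-zero.

\begin{lemma}\label{lem:regular}
Let $v$ be a place and let $\bo u\in\Q_v^n$ satisfy $\nabla H(\bo u)\neq\bo0$. Every neighbourhood of $\bo u$ contains a regular point $\bo u'$ with $H(\bo u')=H(\bo u)$.
\end{lemma}

\begin{proof}
For fixed $(\bo y,\bo z)$ the system $\nabla_{\bo x}H=\bo0$ has finitely many solutions $\bo x$, since $F(\bo x,\bo0)$ is non-singular. The same holds with $\bo x$ and $\bo y$ interchanged. So the points that are not regular form a variety of codimension at least $\min\{n_1,n_2\}\geq2$. Near $\bo u$ the level set of $H$ is a $v$-adic manifold of dimension $n-1$, and no non-empty open part of it lies in such a variety.
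\end{proof}

Let $\Sigma_0$ be the set of primes not exceeding the larger of $p_0(F(\bo x,\bo0))$ and $p_0(G(\bo y,\bo0))$.

\begin{lemma}\label{lem:match}
Let $\Sigma\supset\Sigma_0$ be a finite set of primes. Let $\bo u_p\in\Z_p^n$ for $p\in\Sigma$ and $\bo u_\infty\in\R^n$ be regular points. Fix any sufficiently large $\kappa$ and sufficiently small $\rho>0$, and put $M=\prod_{p\in\Sigma}p^\kappa$. Suppose that $P$ is sufficiently large and that $N=P^dH(\bo u_\infty)$ is an integer with $N\equiv H(\bo u_p)\bmod p^\kappa$ for $p\in\Sigma$. Then $H(\bo u)=N$ has $\gg P^{n-d}$ solutions $\bo u\in\Z^n$ with
\[
v_p(\bo u-\bo u_p)\geq\kappa/2\quad(p\in\Sigma),\qquad|\bo u-P\bo u_\infty|\leq\rho^{1/2}P,\qquad\gcd(\bo u)\mid M.
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:quarters} to $F$ and to $G$, with the same $\Sigma$, $\kappa$ and $\rho$. By the assumptions on $N$, the map $m\mapsto N-m$ is a bijection from $I_F$ to $I_G$. Fix $\bo z$ satisfying \eqref{eq:z}. For at least half of the $m\in I_F$, the proposition provides both $\gg P^{n_1-d}$ solutions of $F(\bo x,\bo z)=m$ and $\gg P^{n_2-d}$ solutions of $G(\bo y,\bo z)=N-m$. There are $\gg P^d$ such $m$ and $\gg P^{n_3}$ choices of $\bo z$. Altogether we get $\gg P^{n-d}$ solutions with the required properties.
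\end{proof}

\subsection{Conclusion}\label{ss:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that we wish to approximate given points of $V(\Q_v)$ at finitely many places. As $V$ is everywhere locally soluble, we may enlarge this set of places to $\Sigma\cup\{\infty\}$ with $\Sigma\supset\Sigma_0$. Represent the points by vectors $\bo u_p\in\Z_p^n$ and $\bo u_\infty\in\R^n$. By Lemma~\ref{lem:regular} we may take them to be regular.

Lemma~\ref{lem:match} applies with $N=0$ and every large $P$. If $\kappa$ is large and $\rho$ is small, the resulting zeros of $H$ define points of $V(\Q)$ as close as we please to the given ones. This proves density. These points have height $O(P)$. Each arises from at most $2M$ of the zeros, because $\gcd(\bo u)\mid M$. Taking $P$ to be a small constant multiple of $B$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sum}]
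A general rational subspace of dimension $n_0(d)$ meets the cone $\nabla F=\bo0$ only at the origin. By Bertini's theorem the restriction of $F$ to it is non-singular. Choose coordinates on this subspace and on a rational complement, and do the same for $G$. Let $\bo z$ consist of the coordinates on the two complements. After clearing denominators, $H$ satisfies the hypotheses of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Apply Proposition~\ref{prop:quarters} with no variables $\bo z$ and with arbitrary non-zero local points. It yields $\gg P^d$ represented integers of size $O(P^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waring}]
Take $\Sigma=\Sigma_0$. Replacing $H$ by $-H$ if necessary, we may suppose that $N>0$. By real solubility and Lemma~\ref{lem:regular}, there is a regular $\bo u_\infty\in\R^n$ with $H(\bo u_\infty)=1$.

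The set $\ca K=\prod_{p\in\Sigma}H(\Z_p^n\setminus p\Z_p^n)$ is compact. Let $(\nu_p)\in\ca K$. Since $H$ is non-singular, Lemma~\ref{lem:regular} gives regular points $\bo u_p\in\Z_p^n$ with $H(\bo u_p)=\nu_p$. Fix $\kappa$ and $\rho$ for which Lemma~\ref{lem:match} applies to these points. Finitely many of the open sets $\prod_{p\in\Sigma}(\nu_p+p^\kappa\Z_p)$ obtained in this way cover $\ca K$. By hypothesis $N$ lies in $\ca K$, and hence in one of these sets. Lemma~\ref{lem:match} with $P=N^{1/d}$ now gives the result. The constants depend only on $H$, because only finitely many choices of local data occur.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Birch} B. J. Birch, Forms in many variables. \emph{Proc. Roy. Soc. Ser. A} \textbf{265} (1962), 245--263.

\bibitem{Bourgain} J. Bourgain, Besicovitch type maximal operators and applications to Fourier analysis. \emph{Geom. Funct. Anal.} \textbf{1} (1991), 147--187.

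\bibitem{Browning} T. D. Browning, Rational points on cubic hypersurfaces that split off a form. \emph{Compos. Math.} \textbf{146} (2010), 853--885.

\bibitem{BLS} T. D. Browning, P. Le Boudec and W. Sawin, The Hasse principle for random Fano hypersurfaces. \emph{Ann. of Math.} \textbf{197} (2023), 1115--1203.

\bibitem{BP} T. D. Browning and S. Prendiville, Improvements in Birch's theorem on forms in many variables. \emph{J. reine angew. Math.} \textbf{731} (2017), 203--234.

\bibitem{BST} T. D. Browning, E. Sofos and J. Ter\"av\"ainen, Bateman--Horn, polynomial Chowla and the Hasse principle with probability 1. arXiv:2212.10373.

\bibitem{CD} S. Chow and R. Dietmann, A linear bound in Waring's problem. arXiv:2611.29821.

\bibitem{CGFS} F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer, Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A} \textbf{43} (1986), 23--37.

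\bibitem{CT} T. M. Cover and J. A. Thomas, \emph{Elements of information theory}. 2nd ed., Wiley, 2006.

\bibitem{Davenport} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}. 2nd ed., Cambridge University Press, 2005.

\bibitem{DL} H. Davenport and D. J. Lewis, Homogeneous additive equations. \emph{Proc. Roy. Soc. Ser. A} \textbf{274} (1963), 443--460.

\bibitem{Deligne} P. Deligne, La conjecture de Weil. I. \emph{Publ. Math. IH\'ES} \textbf{43} (1974), 273--307.

\bibitem{DLS} K. Destagnol, J. Lyczak and E. Sofos, Local solubility in generalised Ch\^atelet varieties. Preprint, 2025.

\bibitem{DW1} Y. Diao and L. Wurzinger, Improved bounds in Birch's theorem for forms in many variables. arXiv:2609.00757.

\bibitem{DW2} Y. Diao and L. Wurzinger, Forms and polynomial covers in many variables. arXiv:2611.33114.

\bibitem{GR} B. Green and I. Z. Ruzsa, On the arithmetic Kakeya conjecture of Katz and Tao. arXiv:1712.02108.

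\bibitem{HL} M. Hase-Liu, Birch's theorem over function fields with quadratically many variables. arXiv:2608.27285.

\bibitem{PPW} S. T. Parsell, S. M. Prendiville and T. D. Wooley, Near-optimal mean value estimates for multidimensional Weyl sums. \emph{Geom. Funct. Anal.} \textbf{23} (2013), 1962--2024.

\bibitem{Wooley} T. D. Wooley, On Weyl's inequality, Hua's lemma, and exponential sums over binary forms. \emph{Duke Math. J.} \textbf{100} (1999), 373--423.

\bibitem{XD} B. Xue and H. Dai, Rational points on cubic hypersurfaces that split off two forms. arXiv:1211.4215.

\end{thebibliography}

\end{document}
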